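\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,eucal}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\gt}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\CC}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\U}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\tF}{\widetilde{\mathcal F}}
\newcommand{\bb}{\mathbf b}
\newcommand{\gr}{\operatorname{gr}}
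\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\trdeg}{\operatorname{tr.deg}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Gelfand--Tsetlin subalgebras and subregular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gelfand--Tsetlin formulas describe the action of $\gt{sl}_n$ and $\gt{so}_n$
in the eigenbasis of a commutative subalgebra of the enveloping algebra.
We determine the simple Lie algebras $\g$ for which such formulas can exist.
We prove that $\U(\g)$ contains a Harish-Chandra subalgebra of maximal
transcendence degree if and only if $\g$ is classical. For exceptional $\g$,
no commutative subalgebra of maximal transcendence degree has eigenbases
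in which the Chevalley generators act with a bounded number of terms.
We also prove that a Gelfand--Tsetlin subalgebra, whose eigenvalues are polynomials
of the expected degree in labels that $\g$ shifts by constants, exists only for
$\gt{sl}_n$ and $\gt{so}_n$. In particular, there is none for $\gt{sp}_{2n}$ with $n\ge 3$.
The obstructions come from the subregular singularity of the nilpotent cone,
and they apply to other symplectic singularities as well.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\g$ be a complex simple Lie algebra. A commutative subalgebra of the enveloping
algebra $\U(\g)$ has transcendence degree at most $\bb(\g)=(\dim\g+\rk\g)/2$, and we
call it {\em complete} when this value is reached. The oldest complete subalgebras
are those behind the work of Gelfand and Tsetlin \cite{GT1,GT2} on $\gt{sl}_n$ and
$\gt{so}_n$. They have two distinct properties. First, they act with simple spectrum
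on every irreducible finite-dimensional module. Second, the action of $\g$ in the
resulting bases is given by short formulas. The basis vectors are labelled by patterns,
the eigenvalues are polynomials in the entries of a pattern, and a generator of $\g$
changes a pattern in one of finitely many ways. It is an old question whether the other
simple Lie algebras admit anything of this kind.

The first property is now available in every type. Vinberg \cite{Vi} asked for
quantisations of the Mishchenko--Fomenko subalgebras of $\cS(\g)$ and observed that the
Gelfand--Tsetlin system of type {\sf A} is a limit of these subalgebras. The quantisations
${\mathcal A}_\mu$ were constructed by Rybnikov \cite{Ry} and by Feigin, Frenkel, and
Toledano Laredo \cite{FFT}. For real regular semisimple $\mu$ they have simple spectrum
\cite{FFR}, and so do their real limits \cite{HKRW}. Molev and Yakimova \cite{MY} produced
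further complete subalgebras as nilpotent limits. They also gave explicit generators
for a limit ${\mathcal{GT}}(\gt{sp}_{2n})$, which they proposed as a symplectic counterpart
of the Gelfand--Tsetlin subalgebra.

The second property has remained confined to the original cases. By Kr\"amer's
classification \cite{Kr}, the method of multiplicity-free chains of subalgebras does not
extend to other types. This says nothing about commutative subalgebras of a different
origin, and the work just cited shows that there are many of them. Molev's basis for
$\gt{sp}_{2n}$ \cite{Mo} does come with explicit formulas, but it is built from twisted
Yangians and is not defined as an eigenbasis. The present paper considers all complete
subalgebras at once.

Drozd, Futorny, and Ovsienko \cite{DFO} isolated the finiteness which underlies the
Gelfand--Tsetlin formulas. A commutative subalgebra $\Gamma$ is a {\em Harish-Chandra
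subalgebra} if each bimodule $\Gamma u\Gamma$ is finitely generated on both sides.
This notion is the basis of the theory of Gelfand--Tsetlin modules and of Galois
orders \cite{FO}. Our first main result, Theorem~\ref{thm-HC}, states that
{\em $\U(\g)$ has a complete Harish-Chandra subalgebra if and only if $\g$ is classical}.
The negative part makes no assumption on the generators of $\Gamma$ or on their degrees.
It implies that the enveloping algebra of an exceptional Lie algebra is not a Galois
order over any complete subalgebra.

The result also has a form which involves only matrices. Suppose that $\g$ is exceptional
and that a complete subalgebra acts diagonalisably on all irreducible finite-dimensional
modules. Then, in its eigenbases, the number of nonzero entries in a column of the matrices
of the Chevalley generators is unbounded; see Theorem~\ref{thm-sparse}.
In particular, the eigenbases of ${\mathcal A}_\mu$ and of its limits cannot be
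described by formulas with a bounded number of terms.

The Harish-Chandra subalgebra which we construct for $\gt{sp}_{2n}$ contains nilpotent
elements of $\g$, so it has no eigenbases. Our second main result explains why it cannot be
improved to a full analogue of the classical construction. We call $\Gamma$ a
{\em Gelfand--Tsetlin subalgebra} if it is an algebra of invariant polynomials in $\bb(\g)$
labels, with polynomial degree equal to degree in $\U(\g)$, and if $\g$ shifts the labels
by constants (Definition~\ref{df-GT}). Theorem~\ref{thm-GT} states that
{\em a Gelfand--Tsetlin subalgebra exists if and only if $\g$ is isomorphic to $\gt{sl}_n$
or $\gt{so}_n$}. The condition on degrees is used in type {\sf C}, and we do not know
whether it can be dropped there.

Both proofs take place on the nilpotent cone. A complete Poisson-commutative subalgebra
must contain a function which vanishes on the subregular orbit, and we study this function
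along the Dynkin curve of the Springer resolution. In the exceptional types its Hamiltonian
flow cannot be given by exponential polynomials. In type {\sf C} the labels produce a double
cover of the regular nilpotent orbit to which the dilations lift, and there is no such cover.
The arguments apply to symplectic singularities in general; see
Theorems~\ref{thm-flow}, \ref{thm-quant}, and~\ref{thm-cover}.

Testing local finiteness on leading monomials is an idea which goes back to Dixmier's
study of the Weyl algebra \cite{Di}. Valuations compatible with a Poisson bracket are studied
systematically in \cite{HTWZ}. The analysis in codimension one in Section~\ref{sec-labels}
is modelled on that of Coulomb branches by Braverman, Finkelberg, and Nakajima \cite{BFN}.
The chain of subalgebras used in type {\sf C} is built from Shtepin's intermediate
Lie algebras \cite{Sh}.

The Lie algebra $\g$ is defined over $\CC$. In order to treat the generic central character,
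the results on symplectic singularities in Sections~\ref{sec-prelim} and~\ref{sec-flows} are
stated over any algebraically closed field $\kk$ of characteristic zero.

\section{Preliminaries on commutative subalgebras and symplectic leaves}\label{sec-prelim}

\subsection{Harish-Chandra subalgebras}
Let $\U$ be an associative $\kk$-algebra without zero divisors.

\begin{df}
A commutative subalgebra $\Gamma\subset\U$ is a {\em Harish-Chandra subalgebra} if
$\Gamma u\Gamma$ is finitely generated as a left and as a right $\Gamma$-module for every
$u\in\U$. It is {\em weakly Harish-Chandra} if every $\Gamma u\Gamma$ has finite rank as a right
$\Gamma$-module. Equivalently, $\Gamma$ acts locally finitely on the vector space
$\U\otimes_\Gamma\Frac\Gamma$ over $\Frac\Gamma$.
\end{df}

\begin{ex}\label{ex-Galois}
Suppose that $\U$ is embedded in a crossed product of a field $L$ with a monoid of
automorphisms of $L$, in such a way that $L$ is a finite extension of $\Frac\Gamma$. Then
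$\Gamma u\Gamma$ lies in a finite sum of subspaces $\sigma L$, where $\sigma$ belongs to the monoid.
Hence $\Gamma$ is weakly Harish-Chandra. This covers the Galois rings and Galois orders of \cite{FO}.
\end{ex}

Let $R$ be a Poisson domain. For $a\in R$ put $\xi_a=\{a,\cdot\,\}$. We say that $a$ is
{\em elementary} if for every $f\in R$ the elements $f,\xi_af,\xi_a^2f,\dots$ are linearly
dependent over $\ker\xi_a$. Over $\CC$, this implies that every regular function is an
exponential polynomial in time along a general trajectory of $a$. The operator $\xi_a$ is linear
over $\Frac(\ker\xi_a)$, so it suffices to check the condition for $f$ in a spanning set of $R$.

Suppose now that $R=\kk[X]$ is finitely generated and non-negatively graded, with $R_0=\kk$
and with a bracket of degree $-d<0$. A {\em quantisation} of $R$ is a filtered algebra $\U$ with
$\gr\U=R$ and $[\U_i,\U_j]\subset\U_{i+j-d}$, such that the commutator induces the given bracket.
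The inequality in the next lemma goes back to Borho and Kraft \cite{BK}.

\begin{lm}\label{lm-symbol}
Let $\Gamma$ be a commutative subalgebra of a quantisation $\U$ of $R$. Then $A=\gr\Gamma$ is
Poisson-commutative and $\trdeg A\ge\trdeg\Gamma$. If $\Gamma$ is weakly Harish-Chandra, then every
homogeneous element of $A$ is elementary.
\end{lm}

\begin{proof}
The commutativity is clear. Put $t=\trdeg A$ and choose an irreducible closed subvariety
$X'\subset X$ of dimension $t$ on which a transcendence basis of $A$ stays algebraically
independent. Then $A$ embeds in $\kk[X']$. Hence $\dim(\Gamma\cap\U_i)=O(i^t)$, which gives
$\trdeg\Gamma\le t$.

Let $a\in A$ and $f\in R$ be the symbols of $\gamma\in\Gamma$ and $u\in\U$. We may assume that
$\xi_a^nf\ne0$ for all $n$. Then $\xi_a^nf$ is the symbol of $u_n=(\ad\gamma)^nu$. The $u_n$ lie in
$\Gamma u\Gamma$, so there is a nontrivial relation $\sum u_nc_n=0$ with $c_n\in\Gamma$. Its part
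of top degree is a nontrivial relation among the $\xi_a^nf$ with coefficients in $A$.
\end{proof}

\subsection{Gelfand--Tsetlin subalgebras}
Let ${\sf L}_u$ and ${\sf R}_u$ denote left and right multiplication by $u\in\U(\g)$.
For a polynomial $\gamma$ on a vector space $\cV$ and $m\in\cV$, set $\gamma_m(p)=\gamma(p+m)$.

\begin{df}\label{df-GT}
A commutative subalgebra $\Gamma\subset\U(\g)$ is a {\em Gelfand--Tsetlin subalgebra} if there are
a vector space $\cV$ of dimension $\bb(\g)$, a finite group $W\subset{\rm GL}(\cV)$, a finite
$W$-stable set $M\subset\cV$, and an identification $\Gamma=\CC[\cV]^W$ such that
\begin{itemize}
\item[({\sf i})] the degree of each $\gamma\in\Gamma$ in the canonical filtration of $\U(\g)$
equals its degree as a polynomial on $\cV$;
\item[({\sf ii})] $\prod_{m\in M}({\sf L}_\gamma-{\sf R}_{\gamma_m})\,x=0$ for all $\gamma\in\Gamma$ and $x\in\g$.
\end{itemize}
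\end{df}

The product in ({\sf ii}) is expanded as a polynomial in ${\sf L}_\gamma$. Its coefficients are
symmetric in the $\gamma_m$ and therefore lie in $\Gamma$. One should think of the points of $\cV$
as patterns. Suppose that $\Gamma$ is diagonalisable on finite-dimensional modules, and that $x$
sends an eigenvector with pattern $p$ to a sum of eigenvectors with patterns in $p+M$.
Then ({\sf ii}) holds on all finite-dimensional modules and hence in $\U(\g)$.

Condition ({\sf ii}) shows that $\Gamma x\Gamma$ is a finitely generated right $\Gamma$-module for
$x\in\g$. The elements with this property form a subalgebra. Thus a Gelfand--Tsetlin subalgebra
is complete and weakly Harish-Chandra.

\begin{ex}\label{ex-GT}
Let $\g=\g_0\supset\g_1\supset\dots$ be one of the chains
$$
\gt{sl}_n\supset\gt{gl}_{n-1}\supset\dots\supset\gt{gl}_1,\qquad
\gt{so}_n\supset\gt{so}_{n-1}\supset\dots\supset\gt{so}_2,
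$$
and let $\Gamma$ be generated by the centres of the $\U(\g_i)$. It is classical that the basic
symmetric invariants of the $\g_i$ form $\bb(\g)$ algebraically independent elements of $\cS(\g)$.
Let $\cV$ be the sum of the duals of Cartan subalgebras of the $\g_i$, and let $W$ be the product
of the Weyl groups. The Harish-Chandra isomorphisms give $\Gamma=\CC[\cV]^W$ and ({\sf i}).
The tensor product rule gives ({\sf ii}), where $M$ is the product of the sets of weights of the
$\g_i$-modules $\g$.
\end{ex}

\subsection{Leaves of codimension two}\label{subsec-leaves}
Let $X$ be an affine variety of dimension $2N$ with symplectic singularities \cite{Be}, and put
$R=\kk[X]$. Let $\Sigma$ be an irreducible component of the singular locus which has codimension
two in $X$. At a general point of $\Sigma$, the variety $X$ is formally the product of a smooth
variety and a Kleinian singularity. The minimal resolution $Y$ of a small neighbourhood of the
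generic point of $\Sigma$ is symplectic; see \cite{Ka,Na}.

Let $L$ be an algebraic closure of $\kk(\Sigma)$. The fibre of $Y$ over the corresponding
$L$-point of $\Sigma$ is a union of projective lines $C_i$. They meet transversally according to
a simply laced Dynkin diagram, and the Galois group of $L/\kk(\Sigma)$ acts on them by diagram
automorphisms. Let $D_i$ be the prime divisor of $Y$ which contains $C_i$, and let $\ord_i$ be the
order of vanishing along $D_i$. A function $a\in R$ vanishes on $\Sigma$ if and only if
$\ord_ia>0$ for one, or equivalently for every, $i$. The divisor of a nonzero $a\in R$ has degree
zero on $C_i$, and its non-exceptional part has non-negative degree. Therefore
\begin{equation}\label{concave}
2\ord_ia\ge\sum_{j\text{ adjacent to }i}\ord_ja.
\end{equation}

We call $\Sigma$ {\em branched} if the diagram has a vertex of valency three. We then denote this
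vertex by $0$ and its neighbours by $1,2,3$. We call $\Sigma$ {\em exceptional} if the diagram is
of type {\sf E}, or if it is of type ${\sf D}_4$ and the Galois group is transitive on $\{1,2,3\}$.

Let $\Sigma$ be branched. Then $D_0\to\Sigma$ is generically smooth with fibre $C_0$. Since
$\mathbb P^1$ has no regular $1$-forms, the tangent lines to the fibres lie in the kernel of the
restriction of the symplectic form to $D_0$. This kernel is one-dimensional. Hence the Poisson
tensor identifies the conormal bundle of $D_0$ with the tangent bundle along the fibres.

\begin{lm}\label{lm-vanish}
Let $\Sigma$ be branched and let $A\subset R$ be a Poisson-commutative subalgebra with
$\trdeg A\ge N$. Then some nonzero element of $A$ vanishes on $\Sigma$.
\end{lm}

\begin{proof}
Otherwise there are $a_1,\dots,a_N\in A$ which are algebraically independent on $\Sigma$.
Let $t$ be a local equation of $D_0$. At a general point of $D_0$ the covectors
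$da_1,\dots,da_N,dt$ are linearly independent. At this point we also have $\{t,a_i\}=0$, because
$a_i$ is constant along the fibres. This gives an isotropic subspace of dimension $N+1$ in a
symplectic space of dimension $2N$, which is impossible.
\end{proof}

Our main example is the nilpotent cone $\cN\subset\g\cong\g^*$. It has dimension $2N$, where
$N=\bb(\g)-\rk\g$. Its ideal is generated by the basic invariants, which form a regular sequence,
and every central reduction of $\U(\g)$ is a quantisation of $\CC[\cN]$ \cite{Ko}.
The singular locus $\Sigma$ is the closure of the subregular orbit. By the results of Brieskorn,
Steinberg, and Slodowy \cite[\S\S\,6--8]{Sl}, the diagram of $\Sigma$ is that of $\g$ in the simply
laced types. In types ${\sf B}_n$, ${\sf C}_n$, ${\sf F}_4$, ${\sf G}_2$ it is
${\sf A}_{2n-1}$, ${\sf D}_{n+1}$, ${\sf E}_6$, ${\sf D}_4$, respectively. In type ${\sf G}_2$ the
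stabiliser of a subregular element permutes the three outer lines transitively, so the Galois group
does too. Thus $\Sigma$ is exceptional for every exceptional $\g$, and it is branched for
$\gt{sp}_{2n}$ with $n\ge3$.

\section{Hamiltonian flows near an exceptional leaf}\label{sec-flows}

We keep the notation of Section~\ref{subsec-leaves}.

\begin{thm}\label{thm-flow}
Suppose that $\Sigma$ is exceptional. Then no nonzero function $a\in R$ which vanishes on $\Sigma$
is elementary.
\end{thm}

\begin{proof}
Put $C=C_0$ and $k=\ord_0a>0$.

{\it Step 1: leading terms.}
A nonzero $g\in R$ with $\ord_0g=i$ defines a nonzero section of the $i$-th power of the conormal
bundle of $D_0$. By Section~\ref{subsec-leaves}, it restricts to a nonzero section $\bar g$ of
$T_C^{\otimes i}\cong\cO(2i)$. We regard $\bar g$ as a function on $T^*C$ of degree $i$ along the
fibres. Let $t$ be a local equation of $D_0$ and let $\partial$ be the restriction of
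$\{t,\cdot\,\}$ to $D_0$. If $g=t^ig_0$ and $h=t^jh_0$, then
$$
\{g,h\}\equiv t^{i+j-1}\,(i\,g_0\,\partial h_0-j\,h_0\,\partial g_0)\pmod{t^{i+j}}.
$$
This is the formula for the canonical bracket on $T^*C$. Consequently, if
$\{\bar g,\bar h\}\ne0$, then it is the leading term of $\{g,h\}$.

{\it Step 2: every zero of $\bar a$ on $C$ has multiplicity less than $k$.}
The divisor of $\bar a$ has degree $2k$ and is invariant under the Galois group. For $j=1,2,3$ it
contains the point $C\cap C_j$ with multiplicity at least $k_j=\ord_ja$. Suppose that the arm of the
diagram which starts at $j$ has $l$ vertices. By \eqref{concave}, the orders of $a$ at the vertex
$0$ and along this arm, followed by a zero, form a concave sequence. Hence $k_j\ge kl/(l+1)$.

In type {\sf E} at most one arm has a single vertex. So the sum of any two of the $k_j$ is at least
$k/2+2k/3>k$. Every point of $C$ is different from at least two of the points $C\cap C_j$, and the
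claim follows. In type ${\sf D}_4$ the three points $C\cap C_j$ are Galois conjugate, so their
multiplicities are equal and at most $2k/3$. Any other point has multiplicity at most $2k-3k/2$.

{\it Step 3: a test function.}
Every nonzero element of $\kk(D_0)$ is a ratio $\bar f/\bar g$, where $f,g\in R$ have the same order.
Multiplying $f$ and $g$ by $a$, we can make this order positive. Not all of these ratios are constant
on $C$. Hence there is $f\in R$ of order $l>0$ such that the rational function
$\bar f^{\,k}/\bar a^{\,l}$ on $C$ is not constant. Choose a coordinate $x$ on $C$ which vanishes
at one of its poles, and let $p$ be the conjugate coordinate on $T^*C$, with $\{p,x\}=1$.

For a nonzero $g\in R$, let $x^jp^i$ be the monomial of lowest order in $x$ that occurs in $\bar g$.
The map $g\mapsto(i,j)$ is a valuation for the lexicographic order. Let $x^\kappa p^k$ be the monomial
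of $a$, and put
$$
{\sf h}(g)=kj-\kappa i.
$$
The function ${\sf h}$ is additive on products. By Step~2 we have $\kappa<k$, and by the choice of
$x$ we have ${\sf h}(f)<0$. Now
$$
\{x^\kappa p^k,x^jp^i\}=(kj-\kappa i)\,x^{j+\kappa-1}p^{i+k-1}.
$$
Together with Step~1, this shows that
$$
{\sf h}(g)\ne0\quad\Longrightarrow\quad \xi_ag\ne0\quad\text{and}\quad
{\sf h}(\xi_ag)={\sf h}(g)-(k-\kappa).
$$
In particular, ${\sf h}$ vanishes on the nonzero elements of $\ker\xi_a$. By induction, all the
$\xi_a^nf$ are nonzero and ${\sf h}(\xi_a^nf)={\sf h}(f)-n(k-\kappa)$. Therefore the nonzero terms of
a sum $\sum c_n\xi_a^nf$ with $c_n\in\ker\xi_a$ have pairwise different valuations. Such a sum is zero
only if all $c_n$ are zero.
\end{proof}

\begin{thm}\label{thm-quant}
Suppose that $R=\kk[X]$ is graded as in Section~\ref{sec-prelim} and that $X$ has an exceptional
leaf $\Sigma$. Then a weakly Harish-Chandra subalgebra of any quantisation of $R$ has transcendence
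degree less than $N=\frac12\dim X$.
\end{thm}

\begin{proof}
Let $\Gamma$ be a weakly Harish-Chandra subalgebra with $\trdeg\Gamma\ge N$. The ideal of $\Sigma$ is
graded. By Lemmas~\ref{lm-symbol} and~\ref{lm-vanish}, it contains a nonzero homogeneous element of
$\gr\Gamma$, and this element is elementary. This contradicts Theorem~\ref{thm-flow}.
\end{proof}

\begin{ex}
({\sf i}) The theorem applies to all central reductions of $\U(\g)$ with $\g$ exceptional.
It also applies to the central reductions of the finite ${\mathcal W}$-algebras $\U(\g,e)$ with $\g$ of
type {\sf E} or ${\sf F}_4$ and $e$ not regular. These quantise the intersection of $\cN$ with a
Slodowy slice \cite{Pr}, and the slice meets the subregular orbit transversally.

({\sf ii}) A quantised Kleinian singularity of type {\sf E} has no weakly Harish-Chandra subalgebra
other than $\kk$. In contrast, those of types {\sf A} and {\sf D} are Galois orders; see \cite{FO,Ha}.
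\end{ex}

\begin{rmk}
The proof of Lemma~\ref{lm-symbol} works equally well for filtered Poisson deformations of $R$.
Hence, for exceptional $\g$, a regular semisimple coadjoint orbit has no complete commutative
algebra of elementary polynomials. There is thus no exceptional analogue of the complex
Gelfand--Tsetlin flows of Kostant and Wallach \cite{KW}.
\end{rmk}

\section{Harish-Chandra subalgebras of enveloping algebras}

Let $G$ be the simply connected group with Lie algebra $\g$. For a subalgebra $\gt s\subset\g$,
let $Z(\gt s)$ be the centre of $\U(\gt s)$. The symmetrisation map shows that
$\gr Z(\gt s)=\cS(\gt s)^{\gt s}$.

\subsection{Classical types}
For reductive subalgebras the following lemma is well known; cf.~\cite{DFO}.

\begin{lm}\label{lm-centre}
Let $S\subset G$ be a connected algebraic subgroup with Lie algebra $\gt s$. Suppose that either
$S$ is reductive, or $S$ has no nontrivial characters and $\cS(\gt s)^{\gt s}$ is finitely generated.
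Then $Z(\gt s)$ is a Harish-Chandra subalgebra of $\U(\g)$.
\end{lm}

\begin{proof}
Put $I=\cS(\gt s)^{\gt s}$. Let $V\subset\U(\g)$ be a finite-dimensional $\ad\gt s$-stable subspace.
We first show that the module of covariants ${\mathcal C}=(\End V\otimes\cS(\gt s))^{\gt s}$ is
finitely generated over $I$. For reductive $S$ this is Hilbert's theorem.

In the other case, choose $c_1,\dots,c_k\in{\mathcal C}$ which form a maximal set that is linearly
independent over $\CC(\gt s^*)$. Each $c\in{\mathcal C}$ is a sum $\sum f_ic_i$ with invariant rational
functions $f_i$. By Cramer's rule, the denominators of the $f_i$ divide a fixed nonzero polynomial
$\delta$. Since $S$ is connected and has no characters, the numerator and denominator of $f_i$ are
invariant, and so are their prime factors. Let $\delta_0$ be the product of the invariant prime factors
of $\delta$, taken with multiplicities. Then ${\mathcal C}\subset\bigoplus_i\delta_0^{-1}Ic_i$, and the
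claim follows because $I$ is Noetherian.

Passing to symbols, we see that ${\mathcal B}=(\End V\otimes\U(\gt s))^{\gt s}$ is finitely generated
over the Noetherian ring $Z(\gt s)$. The product map $V\otimes\U(\gt s)\to\U(\g)$ is a homomorphism of
$\U(\gt s)$-bimodules, where $\gt s$ acts diagonally on the left. Both the left and the right action of
$Z(\gt s)$ on $V\otimes\U(\gt s)$ are given by elements of ${\mathcal B}$. For $u\in V$, the bimodule
$Z(\gt s)uZ(\gt s)$ therefore lies in the image of ${\mathcal B}(u\otimes1)$, and it is finitely generated
on the right. The principal anti-automorphism gives the same on the left.
\end{proof}

\begin{prop}\label{prop-classical}
If $\g$ is classical, then $\U(\g)$ has a complete Harish-Chandra subalgebra.
\end{prop}

\begin{proof}
Finitely many commuting, finitely generated Harish-Chandra subalgebras generate a Harish-Chandra
subalgebra. Hence Lemma~\ref{lm-centre} and Example~\ref{ex-GT} settle the cases of $\gt{sl}_n$
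and $\gt{so}_n$.

Let $\g=\gt{sp}(V,\omega)\cong S^2V$, with a symplectic basis $e_1,\dots,e_n,f_1,\dots,f_n$ of $V$.
For $0\le j\le n$, put $V_j=\langle e_1,\dots,e_j\rangle$ and let $S_j\subset G$ be the pointwise
stabiliser of $V_j$. This group is connected and has no characters. Its Lie algebra is
$\gt s_j=S^2(V_j^\perp)$. The $\gt s_j$ are nested, so the centres $Z(\gt s_j)$ generate a commutative
subalgebra $\Gamma$.

A point of $\gt s_j^*$ is a symmetric bilinear form $Q$ on $V_j^\perp$. The entries of $Q|_{V_j}$ are
$S_j$-invariant, and so are the coefficients of
$$
\Delta_j(s)=\det\big((Q+s\omega)|_{V_j^\perp}\big).
$$
This is a polynomial of degree $n-j$ in $s^2$ with leading coefficient $\delta_j=\det(Q|_{V_j})$.

The entries of $Q|_{V_n}$ and the non-leading coefficients of $\Delta_0,\dots,\Delta_{n-1}$ are
$n(n+1)=\bb(\g)$ functions on $\g^*$, and they are algebraically independent. Indeed, take $Q$ block
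diagonal, with the identity matrix on $V_n$ and a symmetric matrix $B$ on
$\langle f_1,\dots,f_n\rangle$. Then $\Delta_j(s)=\det(s^2+B_{>j})$, where $B_{>j}$ is obtained by
deleting the first $j$ rows and columns. The eigenvalues of these nested blocks can be any interlacing
collections of real numbers. So on the subspace where $Q|_{V_n}$ is the identity, the remaining
functions define a dominant map. Thus $\Gamma$ is complete.

It remains to check that $\cS(\gt s_j)^{\gt s_j}$ is finitely generated for $0<j<n$. Let $P_j$ be the
polynomial algebra generated by the entries of $Q|_{V_j}$ and the non-leading coefficients of $\Delta_j$.
If $\delta_j\ne0$, then the unipotent radical of $S_j$ brings $Q$ to a block diagonal form
$Q|_{V_j}\oplus Q'$, and $\Delta_j(s)=\delta_j\det(Q'+s\omega)$. By Chevalley's theorem for
$\gt{sp}_{2n-2j}$, every invariant lies in $P_j[\delta_j^{-1}]$.

Now take the form with $Q(e_i,e_i)=1$ for $i\ne j$, with $Q(f_i,f_i)=b_i$ and $Q(e_j,f_i)=q_i$ for $i>j$,
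and with all other entries zero. Then $Q|_{V_j}$ has corank one and
$$
\Delta_j(s)=-\sum_{i>j}q_i^2\prod_{l>j,\ l\ne i}(s^2+b_l).
$$
For distinct $b_i$, this is an arbitrary polynomial of degree less than $n-j$ in $s^2$. The group
${\rm GL}(V_j)$ is transitive on forms of corank one and only rescales $\Delta_j$. Hence the hypersurface
$\delta_j=0$ in $\gt s_j^*$ dominates the irreducible hypersurface $\delta_j=0$ in $\operatorname{Spec}P_j$.
It follows that $P_j\cap\delta_j\cS(\gt s_j)=\delta_jP_j$, and so $\cS(\gt s_j)^{\gt s_j}=P_j$.
\end{proof}

The coefficients of $\Delta_0$ and $\Delta_1$ generate the Mishchenko--Fomenko subalgebra of a minimal
nilpotent element of $\gt{sp}_{2n}$. In this respect the construction is close to the nilpotent limits
of \cite{MY}.

\subsection{Exceptional types}

\begin{thm}\label{thm-HC}
For a simple Lie algebra $\g$, the following are equivalent:
\begin{itemize}
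\item[({\sf i})] $\U(\g)$ has a complete Harish-Chandra subalgebra;
\item[({\sf ii})] $\U(\g)$ has a complete weakly Harish-Chandra subalgebra;
\item[({\sf iii})] $\g$ is classical.
\end{itemize}
\end{thm}

\begin{proof}
In view of Proposition~\ref{prop-classical}, we only have to show that ({\sf ii}) fails for exceptional
$\g$. Let $\kk$ be an algebraic closure of $\Frac Z(\g)$. The algebra $\U_\kk=\U(\g)\otimes_{Z(\g)}\kk$ is
a central reduction of $\U(\g\otimes\kk)$, so it is a quantisation of $\kk[\cN]$. It contains $\U(\g)$,
since $\U(\g)$ is free over its centre \cite{Ko}.

Let $\Gamma\subset\U(\g)$ be complete and weakly Harish-Chandra. Its $\kk$-span $\Gamma_\kk$ in $\U_\kk$ is
again weakly Harish-Chandra. The transcendence degree of $\Gamma_\kk$ over $\kk$ is at least
$\bb(\g)-\rk\g=N$. This contradicts Theorem~\ref{thm-quant}.
\end{proof}

By Example~\ref{ex-Galois}, the enveloping algebra of an exceptional Lie algebra is not a Galois ring
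over any complete subalgebra.

\subsection{Matrix elements in finite-dimensional modules}

\begin{thm}\label{thm-sparse}
Let $\g$ be exceptional and let $\Gamma\subset\U(\g)$ be a complete commutative subalgebra. Suppose that
a basis of $\Gamma$-eigenvectors is chosen in every irreducible finite-dimensional $\g$-module. Then there
is no constant which bounds, in all these bases, the number of nonzero entries in a column of the matrices
of the Chevalley generators.
\end{thm}

\begin{proof}
Assume that such a constant exists. We may suppose that $Z(\g)\subset\Gamma$. Let $\Xi$ be the set of all
chosen basis vectors. For every $u\in\U(\g)$ there is a constant $c_u$ such that $uv$ is a combination of at
most $c_u$ basis vectors for each $v\in\Xi$. Hence $\dim\Gamma uv\le c_u$.

The domain $\Gamma$ acts faithfully on the sum of all irreducible finite-dimensional modules. So there is an
ultrafilter on $\Xi$ which contains the sets $\{v\mid\gamma v\ne0\}$ for all nonzero $\gamma\in\Gamma$.
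Let $\Omega$ be the corresponding ultrapower of $\CC$, which is an algebraically closed field. The vectors
$v\in\Xi$ define an eigenvector in the ultraproduct of their modules, and its eigenvalue is an embedding
$\Gamma\hookrightarrow\Omega$. On the $\U(\g)\otimes\Omega$-module generated by this eigenvector, $\Gamma$
acts locally finitely over $\Omega$. Put
$$
F=\Frac\Gamma,\qquad \cM=\U(\g)\otimes_\Gamma F,\qquad \cM_\Omega=\cM\otimes_F\Omega.
$$
We have shown that $\cM_\Omega$ has a nonzero quotient on which $\Gamma$ acts locally finitely.

The central character of $\cM_\Omega$ is injective on $Z(\g)$, so it is non-integral with respect to every
root. By Duflo's description of primitive ideals \cite{Du}, the corresponding central reduction is a simple
ring. Gabber's inequality \cite[Thm~9.11]{KL} says that the Gelfand--Kirillov dimension of a finitely
generated module is at least half that of the enveloping algebra modulo its annihilator. So every nonzero
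subquotient of $\cM_\Omega$ has Gelfand--Kirillov dimension at least $N$.

Let $\gamma_1,\dots,\gamma_{\bb(\g)}\in\Gamma$ be algebraically independent. Let $\cM'\subset\cM$ be a
$\U(\g)\otimes F$-submodule, and let $J$ be its preimage in $\U(\g)$, which is a left ideal. Suppose that
$u_1,\dots,u_l\in\U(\g)$ have degree at most $i$ and are $F$-linearly independent in $\cM/\cM'$. Multiply them
on the right by the monomials of degree at most $i$ in the $\gamma_j$. The products have degree $O(i)$ and are
linearly independent in $\U(\g)/J$. Recall that $\dim\g=\bb(\g)+N$.

For $\cM'=0$ we obtain $l=O(i^N)$. By the previous paragraph and the additivity of multiplicities,
$\cM_\Omega$ has finite length. For $\cM'\ne0$ we have $J\ne0$, so $\U(\g)/J$ has Gelfand--Kirillov dimension
less than $\dim\g$ and $l=O(i^{N-1})$. This forces $\cM'=\cM$. Thus $\cM$ is simple.

Consider the intersection of all submodules of $\cM_\Omega$ such that $\Gamma$ acts locally finitely on the
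quotient. It is a proper submodule, and it is stable under $\operatorname{Aut}(\Omega/F)$. Hence it is defined
over $F$, and therefore it is zero. Since the length is finite, finitely many of these submodules already
intersect in zero. So $\Gamma$ acts locally finitely on $\cM_\Omega$, and hence on $\cM$. This means that
$\Gamma$ is weakly Harish-Chandra, which contradicts Theorem~\ref{thm-HC}.
\end{proof}

\section{Systems of labels and the symplectic case}\label{sec-labels}

\subsection{Labels on the nilpotent cone}
Let $R$ be a finitely generated, non-negatively graded Poisson domain with $R_0=\CC$. Put $\cF=\Frac R$ and let
$\cL$ be an algebraic closure of $\cF$. The bracket extends uniquely to $\cL$.

\begin{df}
A {\em system of labels} for $R$ is a finite-dimensional subspace $\cH\subset\cL$ which is stable under the
Galois group of $\cL/\cF$ and has the following properties:
\begin{itemize}
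\item[({\sf i})] each $\eta\in\cH$ is a root of a polynomial $T^l+r_1T^{l-1}+\dots+r_l$ with $r_i\in R_i$;
\item[({\sf ii})] $\{\cH,\cH\}=0$;
\item[({\sf iii})] each $f\in R$ is a finite sum $\sum_{m\in\cH^*}f_m$, where $f_m\in\cL$ and
$\{\eta,f_m\}=\eta(m)f_m$ for all $\eta\in\cH$.
\end{itemize}
The {\em rank} of $\cH$ is the codimension of the subspace of Poisson-central labels.
\end{df}

A nonzero $y\in\cL$ with $\{\eta,y\}=\eta(m)y$ for all $\eta\in\cH$ is a {\em weight vector} of weight $m$.
The components $f_m$ are $\CC$-linear combinations of iterated brackets of $f$ with labels. A label is central
if and only if it vanishes on all weights. Therefore the rank equals the dimension of the $\cL$-span of the
derivations $\xi_\eta$.

\begin{lm}\label{lm-labels}
If $\U(\g)$ has a Gelfand--Tsetlin subalgebra, then $\CC[\cN]$ has a system of labels of rank $N$.
\end{lm}

\begin{proof}
We first construct labels for $\cS(\g)$. By Definition~\ref{df-GT}({\sf i}), $A=\gr\Gamma$ is the graded algebra
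$\CC[\cV]^W$. Let $a\in A$ be homogeneous and take $\gamma=a$ in Definition~\ref{df-GT}({\sf ii}). Write
${\sf L}_\gamma-{\sf R}_{\gamma_m}=\ad\gamma-{\sf R}_{\gamma_m-\gamma}$, expand, and pass to the top degree.
This gives
\begin{equation}\label{classical}
\prod_{m\in M}(\xi_a-\partial_ma)\,x=0\qquad(x\in\g),
\end{equation}
where $\partial_m$ is the derivative in the direction $m$.

Extend the inclusion $A\subset\cS(\g)$ to an embedding $\CC[\cV]\subset\cL$, and put $\cH=\cV^*$. This space is
Galois-stable and satisfies ({\sf i}) and ({\sf ii}). Define $\xi_\eta$ for $\eta\in\cH\otimes\CC(\cV)$ by
linearity over $\CC(\cV)$. Then \eqref{classical} says that
$$
\prod_{m\in M}(\xi_\eta-\eta(m))\,x=0
$$
for $\eta=da$. For a suitable degree, the differentials of the homogeneous $a\in A$ of this degree form a
$\CC$-subspace which spans $\cH\otimes\CC(\cV)$. The identity is polynomial in $\eta$, so it holds for all $\eta$.
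The labels which separate the points of $M$ span $\cH$, and for them the product has distinct roots. Hence $x$ is
a sum of weight vectors, and ({\sf iii}) follows. There are $\bb(\g)$ algebraically independent commuting labels,
so the rank is $\bb(\g)-\rk\g=N$.

The algebra $\CC[\cN]$ is obtained from $\cS(\g)$ by factoring out the basic invariants one at a time, and each
intermediate quotient is a domain. It is therefore enough to pass from $R$ to $R/cR$, where $c$ is homogeneous and
central and $cR$ is prime. Let $\nu$ be an extension of the $c$-adic valuation to a finite Galois extension
$\cF'\supset\cF(\cH)$ of $\cF$. By Abhyankar's lemma, we can choose $\cF'$ so that it contains a root $c^{1/e}$ and
is unramified over $\cF(c^{1/e})$ at $\nu$. Derivations extend to unramified extensions. Hence the valuation ring
$\cO_\nu$ is closed under the bracket, and it has the central uniformiser $c^{1/e}$. Its residue field is a finite
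Galois extension of $\Frac(R/cR)$ with a compatible bracket.

The labels lie in $\cO_\nu$ by ({\sf i}), and then so do the components $f_m$ of each $f\in R$. Thus the image
$\overline{\cH}$ of $\cH$ in the residue field satisfies ({\sf i})--({\sf iii}). It is Galois-stable, because the
decomposition group maps onto the Galois group of the residue field. Every weight vector in $\cF'$ becomes a unit
after multiplication by a power of $c^{1/e}$, and then it reduces to a weight vector. So a non-central label has
non-central image, and the rank is preserved.
\end{proof}

\subsection{Labels along divisors}\label{subsec-divisors}
From now on $R=\CC[X]$, where $X$ has symplectic singularities and dimension $2N$, and $\cH$ is a system of labels
of rank $N$. A central label is a constant, hence zero by ({\sf i}). So $\dim\cH=N$, and a basis of $\cH$ is
algebraically independent. Put
$$
\cV=\cH^*,\qquad \tF=\cF(\cH),\qquad W=\operatorname{Gal}(\tF/\cF).
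$$
The group $W$ preserves the bracket and acts faithfully on $\cV$. Since $R$ is normal, it contains the graded algebra
$A=\CC[\cV]^W$.

Let $\cK\subset\tF$ be the subfield of elements which commute with $\cH$. There are at most $N$ algebraically
independent commuting elements, so $\cK$ is the algebraic closure of $\CC(\cV)$ in $\tF$. If $y$ has weight $m$, then
\begin{equation}\label{eigen}
\{\phi,y\}=(\partial_m\phi)\,y\qquad(\phi\in\cK).
\end{equation}
The weights of the weight vectors in $\tF$ form a $W$-stable subgroup $\Lambda$ which spans $\cV$. Weight vectors with
$\mathbb Z$-independent weights are algebraically independent over $\cK$. Hence $\Lambda$ has rank $N$, and
$\Lambda\otimes\mathbb Q$ is a $W$-stable rational form of $\cV$.

Let $D$ be either a prime divisor of $X$ or one of the divisors $D_i$ of Section~\ref{subsec-leaves}. Its local ring
contains $R$ and is closed under the bracket. Let $\nu$ be an extension of $\ord_D$ to $\tF$. Its values lie in
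$\frac1e\mathbb Z$, where $e$ is the order of the cyclic inertia group. Let $w\in W$ generate this group and let
$\cF_1$ be its fixed field. The extension $\cF_1/\cF$ is unramified at $\nu$, so the valuation ring $\cO_1$ of $\cF_1$
is also closed under the bracket.

\begin{lm}\label{lm-log}
Let $f,g\in\cF_1$ and $h\in\tF$.
\begin{itemize}
\item[({\sf i})] We have $\nu(\{f,h\})\ge\nu(f)+\nu(h)-1$.
\item[({\sf ii})] If $\{f,g\}=0$, $f\ne 0$, $\nu(f)\ne0$, and $\nu(g)=0$, then $\nu(\{g,h\})\ge\nu(h)$.
\end{itemize}
\end{lm}

\begin{proof}
By Kummer theory, $\tF=\cF_1(t^{1/e})$ for some uniformiser $t$ of $\cO_1$. Hence a derivation of $\cF_1$ which
preserves $\cO_1$ and $t\cO_1$ does not decrease $\nu$ on $\tF$. Write $f=t^if_0$ with $f_0$ a unit. The derivation
$tf^{-1}\xi_f=i\,\xi_t+tf_0^{-1}\xi_{f_0}$ is of this kind, which proves ({\sf i}). In ({\sf ii}), $\xi_g$ preserves
$\cO_1$, and $0=\{g,f\}/f=i\{g,t\}/t+\{g,f_0\}/f_0$ shows that $\{g,t\}\in t\cO_1$.
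\end{proof}

The labels are integral over $R$, so $\nu\ge0$ on $\CC[\cV]$. Put
$\gt p_\nu=\{\phi\in\CC[\cV]\mid\nu(\phi)>0\}$.

\begin{lm}\label{lm-types}
Suppose that $\gt p_\nu\ne0$. Then $\gt p_\nu=(\phi)$ is principal, and one of the following holds:
\begin{itemize}
\item[({\sf a})] $e=1$ and $\nu(\phi)=1$;
\item[({\sf b})] $e=2$, the element $w$ is a reflection of $\cV$, the generator $\phi$ is a label with
$w\phi=-\phi$, and $\nu(\phi)=1/2$.
\end{itemize}
\end{lm}

\begin{proof}
The element $w$ preserves $\gt p_\nu$ and acts trivially on $\CC[\cV]/\gt p_\nu$. In particular, $\gt p_\nu$ is spanned
by eigenvectors of $w$. Assume that its height is at least two. Choose eigenvectors $\phi_1,\phi_2\in\gt p_\nu$ whose
differentials are linearly independent modulo $\gt p_\nu$, and put $n_i=e\nu(\phi_i)$. Apply
Lemma~\ref{lm-log}({\sf ii}) to $f=\phi_1^e$, $g=(\phi_1^{n_2}/\phi_2^{n_1})^e$, and a weight vector $h$.
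By \eqref{eigen}, we obtain
$$
\nu\Big(n_2\frac{\partial_m\phi_1}{\phi_1}-n_1\frac{\partial_m\phi_2}{\phi_2}\Big)\ge0\qquad(m\in\Lambda).
$$
Since $\Lambda$ spans $\cV$, Cramer's rule gives $\nu(1/\phi_1)\ge0$, a contradiction.

Thus $\gt p_\nu=(\phi)$, and $\phi$ is an eigenvector of $w$. Choose $m\in\Lambda$ with $\partial_m\phi\notin\gt p_\nu$.
Lemma~\ref{lm-log}({\sf i}), applied to $f=\phi^e$ and a vector $h$ of weight $m$, gives $\nu(\phi)\le1$. For $e=1$ this
is ({\sf a}). If $e>1$, then $w\ne1$ fixes the hypersurface $\phi=0$ pointwise. So this hypersurface is a hyperplane and
$w$ is a pseudo-reflection. It preserves a rational form of $\cV$, hence $e=2$ and $w\phi=-\phi$. The last equality
forces $\nu(\phi)\in\frac12+\mathbb Z$, and ({\sf b}) follows.
\end{proof}

\begin{lm}\label{lm-K}
We have $\cK=\CC(\cV)$.
\end{lm}

\begin{proof}
Let $\widetilde R$ be the integral closure of $R$ in $\tF$. It is the normalisation of the graded domain $R[\cH]$, in
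which the labels have degree one. So it is non-negatively graded, and $B=\widetilde R\cap\cK$ is a graded subalgebra with
fraction field $\cK$.

Let $\nu$ lie over a prime divisor of $X$. If $\gt p_\nu=0$, then $\nu$ is trivial on $\cK$. Otherwise $\phi$ is a
uniformiser of $\nu$ by Lemma~\ref{lm-types}, so $\cK$ is unramified over $\CC(\cV)$ at $\nu$. In both cases the
derivations $\partial_m$ preserve the valuation ring of $\nu$ in $\cK$. Since $B$ is the intersection of these rings, they
preserve $B$. They have degree $-1$, so they are locally nilpotent on $B$. Their common kernel in $\cK$ is $\CC$.
Taylor's formula now gives $B=\CC[\cV]$.
\end{proof}

\begin{lm}\label{lm-compare}
Let $\nu$ be of type {\rm({\sf a})} and let $\nu'$ be of type {\rm({\sf b})}, with $\gt p_\nu=\gt p_{\nu'}=(\eta)$.
Then $2\nu'(f)\ge\nu(f)$ for all $f\in R$.
\end{lm}

\begin{proof}
By Lemma~\ref{lm-K}, we have $2\nu'=\nu$ on $\cK$. Let $w$ be the reflection attached to $\nu'$. We claim that
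\begin{equation}\label{mid}
2\nu'(y)=\nu(y)\quad\text{for every $w$-invariant weight vector $y\in\tF$.}
\end{equation}
The weight of $y$ is fixed by $w$, so $y$ commutes with $\eta$. The numbers $i=\nu(y)$ and $j=\nu'(y)$ are integers.
Take a weight vector $z\in\tF$ whose weight $m$ satisfies $\eta(m)\ne0$. By the Jacobi identity,
$\beta=\{y,z\}/(yz)$ lies in $\cK$. Apply Lemma~\ref{lm-log}({\sf ii}) with $h=z$ twice: to $\nu$ with $f=\eta$ and
$g=y\eta^{-i}$, and to $\nu'$ with $f=\eta^2$ and $g=y\eta^{-2j}$. We find that both
$$
\beta-i\,\eta(m)/\eta\qquad\text{and}\qquad\beta-2j\,\eta(m)/\eta
$$
are regular along the hyperplane $\eta=0$. Hence $i=2j$, which is \eqref{mid}.

The Hamiltonian derivation of any label preserves the valuation ring of $\nu$ and kills its uniformiser $\eta$. So it does
not decrease $\nu$, and $\nu(f_m)\ge\nu(f)$ for all components $f_m$ of $f\in R$. We have $w(f_m)=f_{wm}$, and $\nu'$ is
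$w$-invariant. Applying \eqref{mid} to $y=f_mf_{wm}$, we get
$$
4\nu'(f_m)=2\nu'(y)=\nu(f_m)+\nu(f_{wm})\ge2\nu(f).
$$
Since $f=\sum f_m$, the lemma follows.
\end{proof}

\subsection{A double cover}

\begin{thm}\label{thm-cover}
Suppose that $X$ has a branched leaf $\Sigma$ and that $R=\CC[X]$ has a system of labels of rank $N$. Then there is a
homogeneous $P\in R$ of even degree which has even order along every prime divisor of $X$, but is not a square in $\CC(X)$.
\end{thm}

\begin{proof}
By Lemma~\ref{lm-vanish}, the elements of $A$ which vanish on $\Sigma$ form a nonzero prime ideal. The primes of $\CC[\cV]$
above it are conjugate under $W$. We can therefore choose extensions $\nu_i$ of the valuations $\ord_i$ which all have the
same ideal $\gt p_{\nu_i}=(\phi)$. Let $a\in A$ be a nonzero element that vanishes on $\Sigma$. Then $\ord_ia$ is $\nu_i(\phi)$
times the multiplicity of $\phi$ in $a$. So \eqref{concave} gives
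$$
2\nu_0(\phi)\ge\nu_1(\phi)+\nu_2(\phi)+\nu_3(\phi).
$$
By Lemma~\ref{lm-types}, each $\nu_i(\phi)$ is $1$ or $1/2$. Hence $\nu_0$ is of type ({\sf a}), and $\nu_j$ is of type
({\sf b}) for some $j\in\{1,2,3\}$. In particular, $\phi=\eta$ is a label, and $W$ contains a reflection which sends it to $-\eta$.

Let $P\in A$ be the product of the elements of the orbit $W\eta$. This orbit is stable under the change of sign, so $P$ has
even degree. The line $\CC\eta$ is defined over the rational form of $\cH$. So the only multiples of $\eta$ in the orbit are
$\pm\eta$, and $\eta$ has multiplicity two in $P$. Thus $\ord_jP=1$, and $P$ is not a square in $\CC(X)$.

Let $D$ be a prime divisor of $X$ on which $P$ vanishes. By Lemma~\ref{lm-types}, we can extend $\ord_D$ to a valuation $\nu'$
with $\gt p_{\nu'}=(\eta)$. Assume that $\nu'$ is of type ({\sf b}). By Lemma~\ref{lm-compare} with $\nu=\nu_0$, every function
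which vanishes on $\Sigma$ then vanishes on $D$. This is impossible, because $\Sigma$ has codimension two. So $\nu'$ is of type
({\sf a}) and $\ord_DP=2$.
\end{proof}

For the chain of $\gt{so}_8$ in Example~\ref{ex-GT}, the function $P$ is, up to a scalar, the restriction to $\cN$ of the basic
invariant of degree six in the characteristic polynomial of $\gt{so}_7$.

\begin{thm}\label{thm-GT}
Let $\g$ be a simple Lie algebra. Then $\U(\g)$ has a Gelfand--Tsetlin subalgebra if and only if $\g$ is isomorphic to
$\gt{sl}_n$ or $\gt{so}_n$ for some $n$.
\end{thm}

\begin{proof}
Existence is Example~\ref{ex-GT}, and the exceptional types are excluded by Theorem~\ref{thm-HC}. Since
$\gt{sp}_2\cong\gt{sl}_2$ and $\gt{sp}_4\cong\gt{so}_5$, it remains to exclude $\g=\gt{sp}(V,\omega)$ with $\dim V=2n\ge6$.

Assume that a Gelfand--Tsetlin subalgebra exists. The subregular leaf is branched, so Lemma~\ref{lm-labels} and
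Theorem~\ref{thm-cover} provide a function $P\in\CC[\cN]$. Its square root defines a connected \'etale double cover of the
regular nilpotent orbit.

Let $e$ be a regular nilpotent element. Its stabiliser in $G={\rm Sp}(V)$ is the product of $\{\pm1\}$ and a connected unipotent
group $U$. Hence $G/U$ is the only connected \'etale double cover of the orbit. The symmetric form
$\omega(e^{2n-1}\,\cdot\,,\cdot\,)$ has rank one, so it is the square of a linear form $\ell$. Fix a nonzero $v\in V$ and put
$$
\beta(x)=\omega(x^{2n-1}v,v)\qquad(x\in\cN).
$$
Then $\beta(geg^{-1})=\ell(g^{-1}v)^2$. The function $g\mapsto\ell(g^{-1}v)$ is defined on $G/U$ and changes sign under $-1$.
Thus $\CC(G/U)=\CC(\cN)(\sqrt\beta)$, and it follows that $P/\beta$ is a square in $\CC(\cN)$.

But $P/\beta$ is homogeneous of odd degree. A square root would be an eigenvector for the action of $\CC^\times$ on $\CC(\cN)$
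with a non-integral weight. This is a contradiction.
\end{proof}

In particular, for $n\ge3$ neither the subalgebra ${\mathcal{GT}}(\gt{sp}_{2n})$ of \cite{MY} nor any other limit of the
subalgebras ${\mathcal A}_\mu$ satisfies Definition~\ref{df-GT}.

\begin{rmk}
Let ${\mathcal M}_C$ be the Coulomb branch attached in \cite{BFN} to a connected reductive group with Cartan subalgebra $\gt t$,
Weyl group $W$, and dual torus $T^\vee$. By \cite[\S\,5]{BFN}, there are inclusions of Poisson algebras
$$
\CC[\gt t]^W\subset\CC[{\mathcal M}_C]\subset\CC(\gt t)\otimes\CC[T^\vee].
$$
The elements of $\CC[\gt t]^W$ are therefore elementary. By Lemma~\ref{lm-vanish} and Theorem~\ref{thm-flow}, the nilpotent cone
of an exceptional Lie algebra is not isomorphic to any ${\mathcal M}_C$ as a Poisson variety. If the grading is positive and
$\gt t^*$ has degree one, then $\gt t^*$ is a system of labels. So the nilpotent cone of $\gt{sp}_{2n}$ with $n\ge3$ is not
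isomorphic to any ${\mathcal M}_C$ as a graded Poisson variety. This agrees with the known picture for the theories $T(G)$ of
Gaiotto and Witten \cite{GW}, where no quiver is known in the exceptional cases and the quiver for the symplectic cone is ``bad''.
\end{rmk}

Theorem~\ref{thm-GT} concerns existence only. We do not know whether every Gelfand--Tsetlin subalgebra of $\U(\gt{sl}_n)$ or
$\U(\gt{so}_n)$ is generated by the centres along a chain of reductive subalgebras.

\end{document}
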